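\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\MBM}{\textsf{Maximum Bipartite Matching}\xspace}
\newcommand{\Sys}{\textsf{SparseSystem}\xspace}
\newcommand{\Basis}{\textsf{CutBasis}\xspace}
\newcommand{\Dec}{\textsf{Decompose}\xspace}
\newcommand{\Ot}{\widetilde O}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\out}{out}

\title{Maximum Bipartite Matching in $\Ot(m)+n^{1+o(1)}$ Time\\
via a Deterministic Algorithm}
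\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chuzhoy and Khanna gave a randomized $n^{2+o(1)}$-time algorithm for maximum bipartite
matching in graphs with $n$ vertices and $m$ edges. Wice has since solved the problem in
near-linear expected time. Deterministic algorithms, however, have reached near-linear time
only when $m$ is within a polylogarithmic factor of $n^2$.

We give a deterministic algorithm with running time $\Ot(m)+n^{1+o(1)}$. This is optimal up
to a polylogarithmic factor once the average degree exceeds a subpolynomial threshold. For
sparser graphs we obtain deterministic time $m\cdot2^{O(\sqrt{\log n\log\log n})}$. Both
bounds extend to maximum flow and minimum-cost flow with polynomially bounded integer data.

The algorithm is a scaling procedure in which every phase halves, on each arc, either the
unit of flow or the unit of cost. A phase solves one sparse system of linear inequalities.
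Our main technical results are a deterministic near-linear time solver for such systems, and
a deterministic construction of the family of cuts from which the systems are built.
\end{abstract}

\tableofcontents

\section{Introduction}

In the \MBM problem we are given a bipartite graph with $n$ vertices and $m$ edges, and we
must find a largest set of pairwise disjoint edges. We assume that no vertex is isolated. The
notation $\Ot(\cdot)$ hides factors polynomial in $\log n$, and a running time of $\Ot(m)$ is
called \emph{near-linear}.

The $O(m\sqrt n)$ bound of Hopcroft and Karp~\cite{HK73} was first improved in sparse graphs
by Madry~\cite{Mad13}, who used an interior-point method. This approach led to randomized
algorithms with running times $\Ot(m+n^{1.5})$~\cite{BLN20} and $m^{1+o(1)}$~\cite{CKL22},
and then to deterministic algorithms with running time $m^{1+o(1)}$~\cite{BCK23,BCK24}. The
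smallest overhead over $m$ that we know for these deterministic algorithms is
$2^{O(\log^{3/4}n\log\log n)}$~\cite{BCK24}.

A second line of work avoids interior-point methods. Chuzhoy and Khanna~\cite{CK24a,CK24b}
obtained a randomized algorithm with running time
$n^2\cdot2^{O(\sqrt{\log n}\cdot\log\log n)}$. Almost-quadratic algorithms followed for
maximum flow~\cite{BBST24}, minimum-cost flow~\cite{HJS26}, and matching in general
graphs~\cite{LLZ26}; the last problem was also solved in randomized almost-linear
time~\cite{OAI26}. Bernstein, Blikstad, Li, Saranurak and Tu~\cite{BBL25} gave a
deterministic $\Ot(n^2)$-time algorithm for vertex-capacitated flow. It was the first
deterministic algorithm for \MBM that is near-linear at some density.

Very recently, Wice~\cite{Wic26} solved minimum-cost flow in near-linear expected time. His
algorithm is randomized in both of its parts: it constructs a family of cuts by a randomized
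cut-matching game, and it optimizes over these cuts by a stochastic coordinate method. We
show that randomness is not needed for near-linear time, except possibly in very sparse
graphs.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm for \MBM with running time $\Ot(m)+n^{1+o(1)}$. There is
also a deterministic algorithm with running time $m\cdot2^{O(\sqrt{\log n\log\log n})}$.
\end{theorem}

The first bound is near-linear whenever $m\ge n^{1+\eps}$ for a fixed $\eps>0$, and the
exponent of the logarithm does not depend on $\eps$. The second bound improves
on~\cite{BCK24} at every density. We prove both for a more general problem.

\begin{theorem}\label{thm:flow}
Both bounds of Theorem~\ref{thm:main} hold for exact maximum flow and minimum-cost flow in
directed graphs whose capacities, costs and demands are integers of absolute value at most
$\poly(n)$.
\end{theorem}

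For these two problems we know of no earlier deterministic near-linear time algorithm at any
density. Our algorithm solves no linear systems and takes no Newton steps. Unlike that
of~\cite{CK24b}, however, it is not an augmenting-path algorithm.

The statement one would most like is a deterministic $\Ot(m)$ bound for all graphs, and we do
not prove it. We do show that it would follow from a deterministic near-linear time algorithm
for expander decomposition, with polylogarithmic loss, in undirected unweighted graphs (see
the end of Section~\ref{sec:basis}).

\subsection{Our Techniques}

We take two ideas from Wice~\cite{Wic26}. The first is to use the cuts of a static congestion
approximator, which we call a \emph{cut basis}, as coordinates for vertex potentials. The
second is to optimize in these coordinates by coupling gradient steps with mirror steps, in
the sense of~\cite{AO17}, using an exponential penalty and visiting coordinates of high
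curvature more often. Our proofs do not use his theorems.

\paragraph{Scaling.}
Every arc has a unit of flow and a unit of cost. We maintain that all near-optimal
primal-dual solutions have $\ell_1$-norm $\Ot(m)$ in these units. A phase finds an
approximate solution in which, on every arc, the flow or the reduced cost is at least half a
unit. It then halves the unit of the other quantity. The usual orthogonality between flows
and potentials shows that the invariant survives. All requirements on the solution are linear
inequalities, and we call the resulting task \Sys.

\paragraph{The \Sys problem.}
In our solver every variable moves with a velocity that is updated only occasionally. The
error caused by an outdated velocity must be paid for by gradient steps. A randomized method
takes these steps at random moments, when the partial derivative has its typical size. We
take a step whenever the available gain reaches a threshold, and then double the threshold. A
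logarithmic number of steps then collects a constant fraction of the \emph{largest} gain
available between two updates, and this always covers the error.

\paragraph{The \Basis problem.}
We follow the bottom-up construction of Li, Rao and Wang~\cite{LRW25}. We also use Sherman's
flow method~\cite{She13}, the binary codes of the isolating cuts technique~\cite{LP20}, and a
trimming step modeled on fair cuts~\cite{LNPS23,LL25}. The random cut player is replaced by a
decomposition of the witness graph, analyzed with the entropy potential of~\cite{KKOV07}.
Deterministic decomposition has an $n^{o(1)}$ overhead, so the witness must be much smaller
than the input graph. A flow in a dense graph, however, may connect $\Omega(m)$ different
pairs of vertices. We resolve this with a \emph{bundling} lemma, which splices the flow paths
into large groups with common endpoints at a small cost in congestion. It is similar in
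spirit to the recursion for short cycles in~\cite{LSY19}.

\subsection{Organization}
Section~\ref{sec:prelim} contains preliminaries. Section~\ref{sec:overview} defines three
intermediate problems, states our results for them, and derives the main theorems.
Section~\ref{sec:solver} solves \Sys, and Section~\ref{sec:scaling} presents the scaling
procedure. Section~\ref{sec:basis} constructs cut bases, and Section~\ref{sec:decompose}
gives the decomposition algorithm used for the second bound.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$, and $m\le\poly(n)$ throughout. We round accuracy parameters and
iteration counts to powers of two. All numbers that we store are then dyadic rationals with
polylogarithmically many bits, so an arithmetic operation takes $\Ot(1)$ time.

We use the following standard tools. An Even--Shiloach tree~\cite{ES81} maintains shortest
paths from a source up to depth $\lambda$, under edge deletions, in total time $O(m\lambda)$.
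Dynamic trees~\cite{ST83} decompose an $s$-$t$ flow into at most $m$ paths and cycles in time
$\Ot(m)$, reporting the amount and the first and last edge of each path. In the same time, a
feasible flow of an integral instance can be rounded to an integral one of no larger
cost~\cite{KP15}.

\paragraph{Multiplicative weights.}
Let $L_1,\dots,L_p$ be affine functions of absolute value at most $K$ on a convex set. In
each iteration, the multiplicative weights method~\cite{AHK12} presents a convex combination
of the $L_j$ and receives a point of the set at which the combination is at most $\eps/2$.
After $O(K^2\eps^{-2}\log p)$ iterations, the average of these points satisfies $L_j\le\eps$
for all $j$. We always supply points at which the combination is nonpositive, and use the
allowance $\eps/2$ to round its coefficients.

\paragraph{Weighted graphs.}
A \emph{weighted graph} is a connected undirected multigraph $G=(V,E)$ with positive integer
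weights $a_e\le\poly(n)$. We write $\partial S$ for the set of edges with exactly one end in
$S$. For vectors $\pi,g$ on $V$, let $\pi(g)=\sum_v\pi(v)g(v)$ and $\pi(S)=\pi(\one_S)$. A
\emph{terminal measure} is a nonnegative integer vector $\pi$ on $V$, bounded by $\poly(n)$.
For $h:V\to\mathbb R$, let
\[
\TV(h)=\sum_{e=uv}a_e|h(u)-h(v)|,\qquad \|h\|_\pi=\TV(h)+\pi(|h|).
\]
We write $\TV_a$ to indicate the weights, and $\TV_H$ for an unweighted multigraph $H$. A
flow $f$ in $G$ satisfies $f(u,v)=-f(v,u)$, and $\out_f(v)$ is the net flow leaving $v$.

\subsection{Cut Bases and Flows}

\begin{definition}[Cut basis]
A family $\cF$ of subsets of $V$ is a \emph{$\pi$-basis of quality $\Gamma\ge1$} if every
vertex lies in $O(\log n)$ of its sets, and every $h:V\to\mathbb R$ can be written as
\[
h=\sum_{S\in\cF}\zeta_S\one_S,\qquad\text{with}\qquad
\sum_{S\in\cF}|\zeta_S|\cdot\|\one_S\|_\pi\le\Gamma\|h\|_\pi.
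\]
A \emph{cut basis} is a $\pi$-basis for $\pi=0$.
\end{definition}

Fix such a family, with $\Gamma\le\poly(n)$. Let $d$ be a vector on $V$, with $d(V)=0$ if
$\pi=0$. Let $\|d\|_\cF$ be the maximum of $|d(S)|/\|\one_S\|_\pi$ over the sets $S\in\cF$
with nonzero denominator. By the definition,
\begin{equation}\label{eq:dual}
|\ip dh|\le\Gamma\|d\|_\cF\|h\|_\pi\qquad\text{for all }h.
\end{equation}
The next two lemmas are variants of Sherman's method~\cite{She13}.

\begin{lemma}\label{lem:flowcut}
Suppose that $\pi\ne0$, and that each direction of each edge $e$ has a capacity in
$[0,2a_e]$. Let $c(Y)$ be the capacity leaving a set $Y$. We are given $F>0$, $0<\eps<1$,
sinks $0\le\sigma\le\pi$, and sources $\rho\ge0$ with $\|\rho\|_\cF\le2$. In time
$\Ot(m/\eps^2)$ we can compute one of the following:
\begin{itemize}
\item a set $Y$ with $\rho(V\setminus Y)+c(Y)+\sigma(Y)<F$; or
\item a flow $f$ obeying the capacities, and vectors $0\le\rho'\le\rho$ and
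$0\le\sigma'\le\sigma$, such that $\rho'(V)=F$ and $\|\rho'-\sigma'-\out_f\|_\cF\le\eps$.
\end{itemize}
\end{lemma}
\begin{proof}
If $\rho(V)<F$, return $Y=\emptyset$. Otherwise consider the triples $(f,\rho',\sigma')$ that
meet all requirements but the last, and let $d=\rho'-\sigma'-\out_f$. We apply multiplicative
weights to the functions $\pm d(S)/\|\one_S\|_\pi$, which are bounded by $5$. A combination
of them has the form $\ip dh$. We minimize it by placing $\rho'$ on the vertices with the
lowest values of $h$, filling the sinks at which $h>0$, and saturating every edge in the
direction of decreasing $h$. With $Y_t=\{v:h(v)>t\}$, the minimum is at most
\[
\int_0^\infty\Big(\max\{0,F-\rho(V\setminus Y_t)\}-\sigma(Y_t)-c(Y_t)\Big)\,dt.
\]
If the minimum is ever positive, one of the sets $Y_t$ is a valid output. Otherwise the
average of the minimizers is a valid output.
\end{proof}

\begin{lemma}\label{lem:route}
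Given $d$ with $\|d\|_\cF\le\eps$, we can compute in time $\Ot(m\Gamma^2)$ a flow $f$ and a
vector $\sigma$ with $d=\out_f+\sigma$, such that $|f|\le3\Gamma\eps a$ and
$|\sigma|\le3\Gamma\eps\pi$.
\end{lemma}
\begin{proof}
Over the box $|f|\le\Gamma\eps a$, $|\sigma|\le\Gamma\eps\pi$, the minimum of
$\ip{d-\out_f-\sigma}{h}$ is $\ip dh-\Gamma\eps\|h\|_\pi$. This is nonpositive
by~\eqref{eq:dual}. Hence $\Ot(\Gamma^2)$ iterations of multiplicative weights leave a
remainder of norm at most $\eps/2$. We repeat this on the remainder, halving $\eps$ each
time. By~\eqref{eq:dual}, after $O(\log n)$ repetitions the remainder has $\ell_1$-norm at
most $\Gamma\eps$. We send it along a spanning tree to a vertex with $\pi(v)\ge1$, or to any
vertex if $\pi=0$.
\end{proof}

\subsection{The Entropy Bound}

The following bound on the length of a cut-matching game is essentially due to~\cite{KKOV07}.

\begin{lemma}\label{lem:entropy}
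Let $M_1,M_2,\dots$ be matchings on $N$ vertices. Suppose that for each $i$ there is a cut
that is crossed by all edges of $M_i$, and by at most $|M_i|/8$ edges of
$M_1,\dots,M_{i-1}$. Then $\sum_i|M_i|\le8N\ln N$.
\end{lemma}
\begin{proof}
Every vertex holds a probability distribution on the vertices, initially concentrated on
itself. A matching replaces the two distributions on each of its edges by their average.
Consider the cut for $M_i$, and call mass \emph{misplaced} if it is held on one side and
originates on the other. Each earlier crossing edge adds at most $1$ to the misplaced mass,
and other edges add nothing. So at most $|M_i|/2$ vertices hold more than $1/4$ of misplaced
mass. At least half of the edges of $M_i$ therefore join distributions at total variation
distance at least $1/2$. By Pinsker's inequality, each such edge increases the sum of the
entropies by at least $1/4$. This sum never decreases and is at most $N\ln N$.
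\end{proof}

\section{High-Level Overview of the Algorithm}\label{sec:overview}

\subsection{The \Sys Problem}

\begin{definition}[\Sys]
The input consists of a matrix $A$, a vector $b$, and parameters $D\ge1$, $0<\eps<1$ and $R$,
where $R$ is at least the total number of rows, columns and nonzeros of $A$. A row is
\emph{long} if it has more than $D$ nonzeros. We are promised that:
\begin{itemize}
\item every row and every column of $A$ has $\ell_1$-norm at most $D$;
\item every column has nonzeros in at most $D$ long rows; and
\item some vector $u$ satisfies $Au\le b$ and $\|u\|_1\le R$.
\end{itemize}
The output is a vector $v$ with $Av\le b+\eps\one$.
\end{definition}

Individual entries of $u$ may be as large as $R$, while every inequality must be met to
within $\eps$.

\begin{theorem}\label{thm:solver}
There is a deterministic algorithm for \Sys that performs $R\cdot\poly(D,1/\eps,\log R)$
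arithmetic operations. If the input consists of $\beta$-bit dyadic numbers, the algorithm
uses numbers with $O(\beta+\log(RD/\eps))$ bits, and the entries of $v$ have
$O(\log(RD/\eps))$ bits.
\end{theorem}

\subsection{The \Basis and \Dec Problems}

The \Basis problem asks for a cut basis of a given weighted graph. Using
Theorem~\ref{thm:solver}, we reduce minimum-cost flow to it.

\begin{theorem}\label{thm:scaling}
Suppose that \Basis can be solved deterministically with quality $\Gamma\le\poly(n)$ in time
$T$, on graphs with $O(n)$ vertices and $O(m)$ edges. Then minimum-cost flow with
polynomially bounded integer data can be solved deterministically in time
$\Ot(m\cdot\poly(\Gamma)+T)$.
\end{theorem}

For a vertex set $Z$, let $\dev_Z(h)=\min_{c\in\mathbb R}\sum_{v\in Z}|h(v)-c|$.

\begin{definition}[\Dec]
The input is an unweighted multigraph $H$ with $N$ vertices and maximum degree at most
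$\Delta$, and a parameter $0<\delta<1$. A solution of \emph{quality} $\gamma\ge1$ is a
partition of $V(H)$ into clusters, with at most $\delta N$ edges between clusters, such that
$\sum_C\dev_C(h)\le\gamma\TV_H(h)$ for all $h$.
\end{definition}

\begin{theorem}\label{thm:basis}
Let $1\le r\le\log n$ be an integer. Suppose that \Dec can be solved deterministically with
quality $\gamma\le\poly(n)$ in time $T$ whenever $N\le\Ot(n^{1+1/r})$ and
$\Delta,1/\delta\le O(\log^2n)$. Then \Basis can be solved deterministically with quality
$\Gamma=\Ot(3^r\gamma)$ in time $\Ot(m\Gamma^2+n^{1+1/r}+T)$.
\end{theorem}

We use two algorithms for \Dec. The first is Chuzhoy's expander decomposition.

\begin{theorem}[\cite{Chu23}]\label{thm:chuzhoy}
There is a deterministic algorithm that, given an $m$-edge graph and $0<\delta<1$, partitions
the vertices so that at most $\delta m$ edges join different parts, and every part induces a
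graph of conductance at least $\delta/\poly\log m$. Its running time is
$m^{1+o(1)}\poly(1/\delta)$.
\end{theorem}

To solve \Dec with it, we make isolated vertices singletons, merge parallel edges, and use
the parameter $\delta/\Delta^2$. If a part $C$ has conductance $\varphi$, then summing over
the level sets of $h$ above and below its median gives
$\dev_C(h)\le\TV_{H[C]}(h)/\varphi$. The second algorithm is given in
Section~\ref{sec:decompose}.

\begin{theorem}\label{thm:decompose}
For every integer $j\ge1$, there is a deterministic algorithm for \Dec with quality
$\poly(\Delta/\delta)(\log N)^{O(j)}$ and running time
$N^{1+2/j}\poly(\Delta/\delta)(\log N)^{O(j)}$.
\end{theorem}

\subsection{Completing the Proofs of Theorems~\ref{thm:main} and~\ref{thm:flow}}

Bipartite matching and maximum flow are special cases of minimum-cost flow. So it suffices to
combine Theorems~\ref{thm:scaling} and~\ref{thm:basis} with an algorithm for \Dec.

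For the first bound we use Theorem~\ref{thm:chuzhoy} and $r=\lceil\log\log n\rceil$.Theorem~\ref{thm:basis} then gives a cut basis of polylogarithmic quality in time
$\Ot(m)+n^{1+o(1)}$, and the bound follows from Theorem~\ref{thm:scaling}.

If we use Theorem~\ref{thm:decompose} with $j=r$ instead, the total running time is
\[
\big(m+n^{1+O(1/r)}\big)\cdot(\log n)^{O(r)}.
\]
The choice $r=\lceil\sqrt{\log n/\log\log n}\rceil$ gives the second bound. We note that a
constant $r$ gives near-linear time for $m\ge n^{1+\eps}$ without
Theorem~\ref{thm:chuzhoy}, with a power of $\log n$ that depends on $\eps$.\qed

\section{An Algorithm for \Sys: Proof of Theorem~\ref{thm:solver}}\label{sec:solver}

We first reduce the theorem to the following special case.

\begin{lemma}\label{lem:core}
Theorem~\ref{thm:solver} holds if all entries of $A$ lie in $[-1,1]$, every row and column
has at most $D$ nonzeros, and the promised vector $u$ is nonnegative.
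\end{lemma}

\subsection{Removing Long Rows and Columns}

Given a row or a column, consider a balanced binary tree whose leaves are its nonzero
entries. For a node $\nu$, let $w_\nu$ be the sum of the absolute values of the entries below
$\nu$, rounded up to a power of two. We introduce new variables and equations in two steps,
writing each equation as two inequalities. Let $\eps'$ be the accuracy to which the new
system is solved.

First we take the tree of each long row $j$. Every node receives a variable $Y_\nu$. We
impose $Y_\nu=(A_{ji}/w_\nu)v_i$ at the leaf of the entry $A_{ji}$, and
$Y_\nu=\sum_{\nu'}(w_{\nu'}/w_\nu)Y_{\nu'}$ at an inner node with children $\nu'$. The row is
replaced by $w_{\rm root}Y_{\rm root}\le b_j$. The errors add at most
$\eps'\sum_\nu w_\nu=O(\eps'D\log R)$ to the violation of the original row. In the solution
that extends $u$, the value $|Y_\nu|$ is at most the sum of $|u_i|$ over the entries below
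$\nu$. Each column meets at most $D$ long rows, so this solution has norm $O(DR\log R)$. Now
every row has $O(D)$ nonzeros, and every column has $\ell_1$-norm $O(D)$.

Next we take the tree of each column $i$ of the resulting system. Every node receives a
variable $X_\nu$. We impose $X_{\rm root}=w_{\rm root}v_i$, and
$X_{\nu'}=(w_{\nu'}/w_\nu)X_\nu$ for each child $\nu'$ of $\nu$. The term $A_{ji}v_i$ is
replaced by $(A_{ji}/w_\nu)X_\nu$, where $\nu$ is its leaf. Each term incurs an error of
$O(\eps'\log R)$, and each row has $O(D)$ terms. The exact solution has $X_\nu=w_\nu v_i$, so
its norm grows by another factor of $O(D\log R)$.

Finally, we write every variable as the difference of two variables, so that a nonnegative
solution exists, and we divide all rows by $O(D)$. Lemma~\ref{lem:core} applies to this
system, with accuracy $\eps/\poly(D,\log R)$.

\subsection{The Algorithm for Lemma~\ref{lem:core}}

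We delete zero columns and replace $b_j$ by $\min\{b_j,R\}$. The vector $u$ remains feasible,
and $|b_j|\le R$ for all $j$. Let $\Lambda=2\lceil\log R\rceil+8$ and $Q=20R\Lambda$. Let $T$
be the least power of two with $T\ge(1+\log Q)/\eps$, and let $\tau$ be the largest power of
two with $\tau\le1/(16DTQ^3)$.

Let $\phi$ be the piecewise linear function that is $0$ on $(-\infty,-1]$, equals $2^k$ at
every integer $k\ge0$, and is linear between consecutive integers. Let
$\psi(x)=\int_{-\infty}^x\phi$. We have $\phi'\le1+\phi$ and $1+\phi(x+1)\le2(1+\phi(x))$.
Hence
\begin{equation}\label{eq:smooth}
\psi(x+y)\le\psi(x)+\phi(x)y+(1+\phi(x))y^2\qquad\text{for }|y|\le1.
\end{equation}
Since $\psi(x)\ge\phi(x-1)$, we also have $\phi\le1+2\psi$, and $\psi(x)\ge2^{x-1}$ for
$x\ge1$.

The algorithm maintains a time $t$, a position $v$ and an auxiliary vector $\omega$, all
initially zero. These determine the quantities
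\[
q=Av-tb,\qquad\lambda_j=\phi(q_j),\qquad g=A^\top\lambda,\qquad
\ell_i=2\sum_{j:A_{ji}\ne0}(1+\lambda_j),\qquad\Phi=\sum_j\psi(q_j).
\]
Thus $g$ is the gradient of $\Phi$ with respect to $v$, and $|g_i|\le\ell_i/2$.

Every variable has its own sequence of \emph{epochs}, the first of which begins at time $0$.
When an epoch of variable $i$ begins, we set its velocity $z_i$ to $\phi(\omega_i)$ rounded
up to a multiple of $\tau$, its threshold $\theta_i$ to $\tau$, and its clock to $0$. We
repeat the following three steps, called a \emph{tick}, until $t=T$, and then output $v/T$.
\begin{enumerate}
\item \textbf{Corrections.} While some $i$ has $g_i^2\ge\theta_i\ell_i$, move $v_i$ against
the sign of $g_i$ by $|g_i|/\ell_i$ rounded down to a multiple of $\tau$, and double
$\theta_i$.
\item \textbf{Motion.} Simultaneously add $\tau z$ to $v$, add $-\tau g$ to $\omega$, add
$\tau$ to $t$, and add $\tau(1+z_i+\ell_i)$ to the clock of every variable $i$.
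\item \textbf{New epochs.} Every variable whose clock is at least $1/2$ begins a new epoch.
\end{enumerate}

\subsection{Analysis of Correctness}

\begin{claim}\label{claim:bounded}
At all times, $\Phi\le Q$, $\sum_j(1+\lambda_j)\le Q$ and $\sum_i(1+z_i)\le Q$.
\end{claim}
\begin{proof}
The bounds hold initially. We consider any operation and assume that they held at all earlier
moments. Then $\ell_i\le2Q$ at those moments, so no clock has exceeded $1$. The clocks have
advanced by at most $T(Q+2DQ)$ in total. Hence at most $7DTQ$ epochs have begun.

Consider a correction of length $\alpha$. Since
$|g_i|/\ell_i\ge\sqrt{\tau/\ell_i}\ge\tau$, we have
$|g_i|/(2\ell_i)\le\alpha\le|g_i|/\ell_i$. By~\eqref{eq:smooth}, $\Phi$ decreases by at least
\[
\alpha|g_i|-\ell_i\alpha^2/2\ge g_i^2/(4\ell_i)\ge\theta_i/4.
\]
So if the threshold of an epoch has reached $\theta$, then the corrections of this epoch have
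decreased $\Phi$ by at least $(\theta-\tau)/4$.

A motion changes each $q_j$ by at most $2\tau Q$. Since $\lambda\ge0$ and $Au\le b$, we have
$\ip\lambda b\ge\ip gu$. By~\eqref{eq:smooth}, the motion therefore increases $\Phi$ by at
most $\tau\ip g{z-u}+4\tau^2Q^3$. The last terms sum to at most $1$ over all ticks. For an
epoch of variable $i$, finished or not, let $z$ be its velocity, $\theta$ its latest
threshold, and $\omega',\omega''$ the first and the latest values of $\omega_i$. Since a
motion changes $\omega$ by $-\tau g$, we get
\begin{equation}\label{eq:account}
\Phi\le\Phi_{\rm initial}+1+\ip u\omega
-\sum_{\rm epochs}\Big(z(\omega''-\omega')+\frac{\theta-\tau}4\Big).
\end{equation}

Fix an epoch, and let $h$ be its duration. In each of its motions, $g_i^2/\ell_i<\theta$. Let
$L$ be the sum of $\tau\ell_i$ over these motions. The clock of the epoch is
$(1+z)h+L\le1$, and so $|\omega''-\omega'|\le L/2\le1/2$. By the Cauchy--Schwarz inequality,
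$(\omega''-\omega')^2\le Lh\theta$. Hence
\[
(1+z)(\omega''-\omega')^2\le(1+z)h\cdot L\cdot\theta\le\theta/4.
\]
As $0\le z-\phi(\omega')\le\tau$, Inequality~\eqref{eq:smooth} gives
\[
\psi(\omega'')-\psi(\omega')\le z(\omega''-\omega')+\frac{\theta-\tau}4+\tau.
\]
We substitute this into~\eqref{eq:account}. The left-hand sides telescope, $\psi(0)=1/2$, and
$7DTQ\tau\le1$. Therefore
\[
\Phi+\sum_i\psi(\omega_i)\le R/2+2+\ip u\omega.
\]
For $x\ge\Lambda$ we have $\psi(x)/2\ge2^{x-2}\ge Rx$. Since $0\le u_i\le R$, it follows that
$u_i\omega_i\le u_i\Lambda+\psi(\omega_i)/2$. We conclude that
$\Phi+\frac12\sum_i\psi(\omega_i)\le2R\Lambda$. Finally, $1+\lambda_j\le2+2\psi(q_j)$, and
$1+z_i\le2(1+\phi(\omega_i))+\tau\le5+4\psi(\omega_i)$. Summing these inequalities proves the
claim.
\end{proof}

At the end of the algorithm, $\psi(q_j)\le Q$ implies $q_j\le1+\log Q$. Hence
$A(v/T)-b=q/T\le\eps\one$, as required.

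\subsection{Analysis of the Running Time}

There are at most $7DTQ$ epochs. A correction requires $\theta_i\le g_i^2/\ell_i\le Q$, so an
epoch contains $O(\log(Q/\tau))$ corrections. We call a correction or a new epoch a
\emph{change} of its variable. Between two changes of the variables in row $j$, the value
$q_j$ is an affine function of $t$. It therefore passes to a different linear piece of $\phi$
only $O(\log Q)$ times. An \emph{event} is a change or such a passage. The number of events
is $R\cdot\poly(D,1/\eps,\log R)$.

We process only the events, using a priority queue, and skip all other ticks. Until the next
event that affects a row of column $i$, the values $g_i$ and $\ell_i$ are affine in $t$,
while $\omega_i$ and the clock of $i$ are quadratic. We store these polynomials. On this
interval the clock is increasing, and $g_i^2-\theta_i\ell_i$ is convex. So the first tick at
which $i$ must change is either the current one, or can be found by binary search. An event
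affects at most $D$ rows and $D^2$ variables, and we recompute their polynomials and their
next events. This gives the stated number of operations.

The entries of $v$ are multiples of $\tau^2$ and are bounded by $\poly(RD/\eps)$. The values
$q,\lambda,g,\ell$ are computed from $v$, $t$ and the input by formulas of constant depth,
and $\omega$ and the clocks are sums of such values. This gives the bounds on the number of
bits, and completes the proofs of Lemma~\ref{lem:core} and Theorem~\ref{thm:solver}.\qed

\section{From \Basis to Minimum-Cost Flow: Proof of Theorem~\ref{thm:scaling}}
\label{sec:scaling}

\subsection{Preprocessing}

We use two standard transformations, which also appear in~\cite{Wic26}. We may assume that
the graph is connected and loopless, that the capacities are positive, and that the demands
sum to zero. Put half of the capacity on every arc. Each vertex that is left with an
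imbalance is joined to a new root by an arc whose capacity is twice this imbalance, directed
so as to absorb it. The new arcs cost more than $n$ times the largest absolute cost. Now the
half-capacity flow is feasible, and an optimal flow avoids the new arcs if and only if the
original instance is feasible.

Next, we replace each arc $(v,w)$ by a \emph{private vertex} $p$, whose supply is the
capacity of the arc, and two uncapacitated arcs. The arc $(p,w)$ has the original cost and
carries the flow. The arc $(p,v)$ has cost $0$ and carries the unused capacity. Let $B$ be
the incidence matrix of the new graph, so that $Bx$ is the vector of net inflows. Let $c$ be
the cost vector, $M=O(m)$ the number of arcs, $x^{\rm in}>0$ the half-capacity flow, and
$b=Bx^{\rm in}$. We must minimize $\ip cx$ subject to $Bx=b$ and $x\ge0$.

\paragraph{Cut bases with private vertices.}
Private vertices do not affect the cost of \Basis. Given weights on the new graph, suppose
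that $a_{pv}\ge a_{pw}$. We replace $p$ by an edge $vw$ of weight $a_{pw}$; this does not
increase $\TV(h)$ for any $h$. Having done so for all private vertices, we compute a cut
basis. We then add $p$ to every set that contains $v$, which preserves the weights of the
cuts, and we add the set $\{p\}$. Its coefficient is $h(p)-h(v)$, and its cut has weight at
most $2a_{pv}$. So the quality increases by at most $2$.

For a proper nonempty set $S$ in a cut basis $\cF$, let $W_S$ be $a(\partial S)$ rounded up
to a power of two. Sums over $S$ below range over these sets. After increasing $\Gamma$ by a
constant factor, every $h$ can be written as
\begin{equation}\label{eq:rep}
h=\text{constant}+\sum_S\zeta_S\one_S,\qquad\text{with}\qquad
\sum_S|\zeta_S|W_S\le\Gamma\TV_a(h).
\end{equation}

\paragraph{Pairs.}
For vertex potentials $y$, let $s(y)=c-B^\top y$. A \emph{pair} $(x,y)$ satisfies $Bx=b$,
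$x\ge0$ and $s(y)\ge0$. Its \emph{gap} is $\ip x{s(y)}$. If $Bx=Bx'=b$, then $x-x'$ is
orthogonal to $s(y)-s(y')$, and so
\begin{equation}\label{eq:orth}
\ip x{s(y')}+\ip{x'}{s(y)}=\ip x{s(y)}+\ip{x'}{s(y')}.
\end{equation}
For every $\mu>0$ there is a pair with $x_es_e(y)=\mu$ on all arcs. Indeed, the feasible
region is compact and contains a positive vector, so we can take the minimizer of
$\ip cx-\mu\sum_e\ln x_e$ with its Lagrange multipliers. We call it the \emph{central pair},
and we use only its existence.

\subsection{The Invariants}

The algorithm runs in phases $t=0,\dots,K-1$. Let $R=(7+8K)M$. We maintain potentials
$\bar y$, with $\bar s=s(\bar y)$, and two powers of two $a_e,\ell_e$ for every arc $e$. The
following hold after $t$ phases.
\begin{enumerate}
\item[(I1)] Every arc has $a_e\ell_e=\mu$, where $\mu=2^{-t}\mu_0$.
\item[(I2)] Every pair with gap at most $M\mu$ satisfies
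$\sum_e(x_e/a_e+s_e(y)/\ell_e)\le(7+8t)M$.
\item[(I3)] $\sum_e|\bar s_e|/\ell_e\le3R$.
\end{enumerate}
Initially, $a_e$ is $x^{\rm in}_e$ rounded down to a power of two, and $\mu_0\le\poly(n)$ is
a power of two with $\mu_0\ge a_e(1+|c_e|)$ for all $e$. The two arcs at a private vertex $p$
have the same value $\ell_e$. We set $\bar y(p)=2\ell_e$, and $\bar y=0$ at all other
vertices. Then $\ell_e\le\bar s_e\le3\ell_e$, which gives (I3), and the pair
$(x^{\rm in},\bar y)$ has gap at most $6M\mu$. Invariant (I2) follows from~\eqref{eq:orth}.
We choose $K=O(\log n)$ so that $3KR^2\,2^{-K}\mu_0<1$, and we use an accuracy
$\eps=\Theta(1/(K\Gamma^2))$ with $\eps\le1/(100K\Gamma^2)$.

\subsection{Implementation of a Single Phase}

We compute a cut basis for the weights $a$, after scaling them to integers. Let
$\chi_{eS}=(B^\top\one_S)_e\cdot a_e/W_S$, so that $\sum_e|\chi_{eS}|\le1$. We then solve the
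following system, with variables $X_e,Z_e,\xi_S$, to accuracy $\eps$:
\begin{align}
&X_e\ge0,\qquad Z_e\ge0,\qquad X_e+Z_e\ge2&&\text{for all }e,\label{eq:local}\\
&Z_e=\bar s_e/\ell_e-\textstyle\sum_S\chi_{eS}\,\xi_S&&\text{for all }e,\label{eq:slack}\\
&\textstyle\sum_e\chi_{eS}X_e=b(S)/W_S&&\text{for all }S,\label{eq:conserve}\\
&\textstyle\frac1R\sum_e(X_e+Z_e)\le1,\label{eq:norm}\\
&\textstyle\frac1R\Big(\sum_e\frac{\bar s_e}{\ell_e}X_e-\sum_S\frac{b(S)}{W_S}\xi_S\Big)
\le\frac MR.\label{eq:gap}
\end{align}

\begin{claim}
This is an instance of \Sys with $D=O(\log n)$ and radius $\Ot(\Gamma R)$.
\end{claim}
\begin{proof}
Let $(x,y)$ be the central pair, whose gap is $M\mu$. Represent $y-\bar y$ as
in~\eqref{eq:rep}, and put $X_e=x_e/a_e$, $Z_e=s_e(y)/\ell_e$ and $\xi_S=\zeta_SW_S/\mu$.
Since $X_eZ_e=1$, Inequalities~\eqref{eq:local} hold. Equations~\eqref{eq:slack}
and~\eqref{eq:conserve} hold by definition, and~\eqref{eq:norm} follows from (I2). The
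expression in parentheses in~\eqref{eq:gap} equals
$(\ip x{\bar s}-\ip b{y-\bar y})/\mu=\ip x{s(y)}/\mu=M$. By (I2) and (I3),
$\TV_a(y-\bar y)\le4R\mu$, and hence $\|\xi\|_1\le4\Gamma R$.

Every arc crosses $O(\log n)$ sets of the basis. So only the
rows~\eqref{eq:conserve}--\eqref{eq:gap} can be long, and every column meets $O(\log n)$ of
them. Applying~\eqref{eq:conserve} to the solution above gives
$\sum_S|b(S)|/W_S=O(R\log n)$. Together with (I3) and $\sum_e|\chi_{eS}|\le1$, this bounds
the $\ell_1$-norm of every row and column by $O(\log n)$.
\end{proof}

Let $(X,Z,\xi)$ be the output of Theorem~\ref{thm:solver}. Define $\tilde x_e=a_eX_e$ and
$\tilde y=\bar y+\mu\sum_S\xi_S\one_S/W_S$. We finish the phase as follows.
\begin{quote}
For every arc $e$, halve $\ell_e$ if $X_e\ge Z_e$, and halve $a_e$ otherwise. Replace
$\bar y$ by $\tilde y$.
\end{quote}

\begin{claim}
The invariants hold at the end of the phase.
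\end{claim}
\begin{proof}
All symbols in this proof refer to the values at the beginning of the phase. Invariant (I1)
is immediate. By~\eqref{eq:local}, \eqref{eq:slack} and~\eqref{eq:norm}, we have
$\sum_e|s_e(\tilde y)|/\ell_e\le R+\eps R+4\eps M\le3R/2$, which gives (I3).

Let $d=B\tilde x-b$. By~\eqref{eq:conserve}, $|d(S)|\le\eps W_S$. So by~\eqref{eq:rep},
\begin{equation}\label{eq:residual}
|\ip dh|\le\eps\Gamma\TV_a(h)\qquad\text{for all }h.
\end{equation}
Consider any pair $(x,y)$ with gap at most $M\mu$, and put $X'_e=x_e/a_e$ and
$Z'_e=s_e(y)/\ell_e$. As before, $\TV_a(y-\bar y)\le4R\mu$. Expanding the reduced costs
around $\bar s$, and using~\eqref{eq:gap} and~\eqref{eq:residual}, we get
\begin{align*}
\ip{\tilde x}{s(y)}+\ip x{s(\tilde y)}
&=\big(\ip{\tilde x}{\bar s}-\ip b{\tilde y-\bar y}\big)+\ip x{s(y)}-\ip d{y-\bar y}\\
&\le(2M+\eps R+4\eps\Gamma R)\mu.
\end{align*}
We divide by $\mu$, replace $s_e(\tilde y)/\ell_e$ by $Z_e$, and then replace $X_e$ and $Z_e$
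by their positive parts. By (I2), each of the two replacements adds at most $\eps R$. Hence
\[
\sum_e\big(X_e^+Z'_e+Z_e^+X'_e\big)\le2M+7\eps\Gamma R\le4M.
\]
By~\eqref{eq:local}, the larger of $X_e,Z_e$ is at least $1/2$. The update increases the sum
in (I2) by $Z'_e$ if $X_e\ge Z_e$, and by $X'_e$ otherwise. So the total increase is at most
$8M$.
\end{proof}

\subsection{Recovering an Optimal Flow}

Let $a^t$ and $\tilde x^t$ be the weights and the flow of phase $t$, and let $a=a^K$ be the
final weights. Consider the convex combination
\[
\hat x=2^{-K}\Big(x^{\rm in}+\sum_{t=0}^{K-1}2^t\tilde x^t\Big).
\]
For an arc $e$, the sequence $2^{t-K}a^t_e$ is nondecreasing and ends at $a_e$. It doubles
exactly in the phases that halve $\ell_e$, and $X_e\ge1/2$ in those phases. If there is such
a phase, the last one contributes at least $a_e/4$ to $\hat x_e$. Otherwise $x^{\rm in}$
contributes at least $a_e$. Every phase contributes between $-\eps a_e$ and $2Ra_e$, and
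$x^{\rm in}$ contributes at most $2a_e$. Therefore $a/8\le\hat x\le(2KR+2)a$.

By~\eqref{eq:residual} and the same monotonicity,
$|\ip{B\hat x-b}h|\le K\eps\Gamma\TV_a(h)$ for all $h$. We compute a cut basis for $a$ and
apply Lemma~\ref{lem:route} with $\pi=0$. It cancels the error $B\hat x-b$, and changes each
$\hat x_e$ by at most $3K\eps\Gamma^2a_e\le a_e/8$. The result is a flow $x$ with $Bx=b$ and
$0\le x\le3KRa$.

Let $(x^*,y^*)$ be an optimal pair. Its gap is zero, so (I2) applies to it, and
\[
\ip cx-\ip c{x^*}=\ip x{s(y^*)}\le3KR\sum_ea_es_e(y^*)\le3KR^2\,2^{-K}\mu_0<1.
\]
Rounding $x$ to an integral flow of no larger cost therefore gives an optimal flow. We have
made $O(\log n)$ calls to \Basis and \Sys, and one call to Lemma~\ref{lem:route}. This proves
Theorem~\ref{thm:scaling}.\qed

\section{From \Dec to \Basis: Proof of Theorem~\ref{thm:basis}}\label{sec:basis}

Let $k$ be the least power of two with $k^r\ge2n$. We construct terminal measures
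$\pi_0,\pi_1,\dots$ of geometrically decreasing total weight, together with a $\pi_j$-basis
for each of them. Each step consists of a labeling stage and a trimming stage. We begin with
the lemma that keeps the instances of \Dec small.

\subsection{Bundling}

\begin{lemma}\label{lem:bundle}
Let $\kappa\ge1$ be an integer, and let $J$ be a bipartite multigraph with $n_0\le k^r$
vertices and $m_0\ge8r^2n_0k\kappa$ edges. In time $\Ot(m_0)$ we can compute a multigraph
$J'$ with the same bipartition, such that $\kappa|E(J')|\ge m_0/2$,
$\kappa\deg_{J'}\le\deg_J$, and $\kappa\TV_{J'}(h)\le3^r\TV_J(h)$ for all $h$.
\end{lemma}
\begin{proof}
We maintain a working multigraph, initially $J$, and a partition of the vertices into
classes, initially a single class. Every working edge lies inside a class. We perform $r$
rounds. At the beginning of a round, as long as some $\kappa$ working edges are parallel, we
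remove them and add one copy to $J'$. All multiplicities are then less than $\kappa$.

Next, we color the vertices and the working edges with $k$ colors. For a vertex $v$ and a
color $c$, let $D(v,c)$ be the number of edges at $v$ whose other endpoint has color $c$,
minus the number of edges at $v$ that have color $c$. We start with one color, so that $D=0$,
and we split every color in two, $\log k$ times. To split a color $c$ into $c'$ and $c''$, we
pair up the vertices of color $c$ inside each class, leaving at most one unpaired. The two
vertices of a pair receive different new colors. The vector $I_c=D(\cdot,c')-D(\cdot,c'')$ is
then a signed sum with one term for each pair, each unpaired vertex, and each edge of color
$c$. We choose the signs in turn, so that every term has a nonpositive inner product with the
sum so far. Then $\sum_c\|I_c\|_2^2$ is at most the sum of the squared norms of the terms.
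Vertices contribute at most $2(\kappa-1)m_0$ to this sum, and edges at most $2m_0$. Since
\[
D(v,c')^2+D(v,c'')^2=\tfrac12\big(D(v,c)^2+I_c(v)^2\big),
\]
the inequality $\|D\|_2^2\le2\kappa m_0$ holds throughout. At the end,
$\|D\|_1\le\sqrt{2n_0k\kappa m_0}\le m_0/(2r)$.

For every $v$ and $c$, we assign to the edges of color $c$ at $v$ distinct \emph{partners}
among the edges from $v$ to vertices of color $c$, for as many of them as possible. At most
$\|D\|_1$ edges lack a partner at some end. Any other edge forms, with its two partners, a
walk of length three. The ends of this walk lie on opposite sides, and have the same class
and the same color. The new working graph has one edge joining the ends of each such walk. We
then refine the classes by color. Every old edge is used at most once in the middle of a
walk, and at most once as a partner at each of its ends. So degrees do not increase, and
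$\TV(h)$ on the working graph grows by a factor of at most $3$.

Each split halves the class sizes, rounding up. After $r$ rounds all classes are singletons,
and so the working graph is empty. At most $m_0/2$ edges were lost, and the others were moved
to $J'$ in groups of $\kappa$.
\end{proof}

\subsection{Labeling}

In this subsection and the next, we are given a terminal measure $\pi$ with $P=\pi(V)>0$, and
a $\pi$-basis $\cF$ of quality $\Gamma$.

\begin{lemma}\label{lem:label}
In time $\Ot(m\Gamma^2+nk+T)$ we can assign a label to every vertex, and split $\pi$ into
nonnegative vectors $\pi^++\pi^-$, so that the following hold.
\begin{enumerate}
\item[(L1)] Let $\rho_0(v)$ be $\pi^-(v)$ plus the weight of the edges joining $v$ to
vertices with other labels. Then $\rho_0(V)\le P/20$.
\item[(L2)] For every $h$ there is a function $\bar h$ that depends only on the label, such
that $\pi^+(|h-\bar h|)\le\alpha\TV(h)$. Here $1\le\alpha\le\Ot(3^r\gamma)$ does not depend
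on $\Gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\beta=O(\log n)$ be a sufficiently large integer, and let $\delta=\Theta(1/\beta)$
satisfy $\delta\le1/(60\beta)$. Let $w$ be the largest power of two with
$w\le\delta P/(32r^2nk)$, and let $\kappa=\lceil m/(nk)\rceil$. We place
$\lfloor\pi(v)/w\rfloor$ \emph{tokens} of weight $w$ at every vertex $v$. The number $N$ of
tokens is $\Ot(nk)$, which is at most $2^\beta$. They account for all but $\delta P$ of the
measure $\pi$.

We maintain a multigraph $H$ on the tokens, initially empty. In every round we solve \Dec on
$H$ with parameter $\delta/32$, and give the clusters distinct codes of $\beta$ bits. For
each bit we apply Lemma~\ref{lem:flowcut}, with capacities $a$, target $F=\delta P$ and
accuracy $\eps\le\delta/(12\Gamma)$. The sources $\rho$ are the weights of the tokens whose
bit is $0$, and the sinks $\sigma$ are the weights of the other tokens.

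Suppose that some bit yields a flow. We route its error by Lemma~\ref{lem:route}. This gives
a flow $f$ with $|f|\le2a$ and $\out_f=\rho'-\sigma'-\sigma''$, where
$\|\sigma''\|_1\le F/4$. We attach a source and a sink, with separate edges for $\rho'$,
$\sigma'$ and $\sigma''$, and decompose the flow into at most $m+3n$ paths. We keep the paths
from $\rho'$ to $\sigma'$, which carry at least $3F/4$. Rounding their amounts down to
multiples of $w/\kappa$ loses at most $4nkw\le F/4$. Let $J$ be the bipartite multigraph on
two copies of $V$ that has, for each unit $w/\kappa$ of each path, an edge joining the ends
of the path. It has at least $F\kappa/(2w)\ge16r^2nk\kappa$ edges, and at most $\Ot(m+nk)$.
Moreover, $(w/\kappa)\TV_J(h)\le2\TV(h)$ for all $h$.

We apply Lemma~\ref{lem:bundle} to $J$. The degree of a vertex in $J'$ is at most the number
of its tokens with the corresponding bit. So $J'$ defines a matching $M$ from tokens with bit
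$0$ to tokens with bit $1$. Extending $h$ from vertices to their tokens, we have
\[
|M|\ge\frac{F}{4w}\ge\frac{\delta N}4,\qquad w\TV_M(h)\le2\cdot3^r\TV(h).
\]
We add $M$ to $H$ and begin the next round. The cut defined by the bit was crossed by at most
$\delta N/32\le|M|/8$ edges of $H$. By Lemma~\ref{lem:entropy}, there are
$O(\log N/\delta)=O(\log^2n)$ rounds. This also bounds the degrees in $H$.

In the last round, every bit yields a set $Y$ with
$\rho(V\setminus Y)+a(\partial Y)+\sigma(Y)<\delta P$. We set this bit of the label of $v$ to
$0$ if $v\in Y$, and to $1$ otherwise. Let $\pi^+(v)$ be the weight of the tokens at $v$
whose code equals the label of $v$. Summing over the bits gives
$\rho_0(V)\le\delta P+2\beta\delta P\le P/20$. For (L2), let $\bar h$ be the median of $h$
over the cluster whose code is the given label, or $0$ if there is no such cluster. Then
\[
\pi^+(|h-\bar h|)\le w\sum_C\dev_C(h)\le w\gamma\TV_H(h)\le O(3^r\gamma\log^2n)\TV(h).
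\qedhere
\]
\end{proof}

\subsection{Trimming}

Let $\cC$ be a collection of disjoint vertex sets, with union $X$. Its \emph{boundary
measure} assigns to $v$ the weight of the edges at $v$ whose ends lie in different parts of
the partition $\cC\cup\{V\setminus X\}$.

\begin{lemma}\label{lem:trim}
In time $\Ot(m\Gamma^2+nk+T)$ we can compute such a collection $\cC$, with boundary measure
$\eta$, so that the terminal measure $\pi'=\eta+\pi\cdot\one_{V\setminus X}$ has the
following properties.
\begin{enumerate}
\item[(T1)] $\pi'(V)\le P/2$.
\item[(T2)] For every $h$ there is a function $\bar h$, constant on each set of $\cC$, such
that $g=|h-\bar h|\cdot\one_X$ satisfies $\pi(g)+\TV(g)\le O(\alpha)\TV(h)$.
\item[(T3)] Every $g\ge0$ satisfies $\pi'(g)\le\pi(g)+5\TV(g)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:label}, and let $G'$ consist of the edges whose ends have equal labels.
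We maintain a set $X$, a flow $f$ in $G'$ with $|f|\le a$, absorbed amounts
$0\le\sigma\le\pi^+/4$, excesses $\rho$ and errors $d$, such that
\begin{equation}\label{eq:preflow}
\rho_0=\out_f+\sigma+\rho+d.
\end{equation}
We also maintain that $\rho\ge0$ on $X$, that $\rho(V\setminus X)\ge0$, that $\sigma=\pi^+/4$
outside $X$, and that every edge of $G'$ between $V\setminus X$ and $X$ is saturated towards
$X$. Initially $X=V$, $\rho=\rho_0$, and $f,\sigma,d$ are zero.

For $Y\subseteq X$, let $\operatorname{res}(Y)$ be the residual capacity in $G'$ from $Y$ to
$X\setminus Y$, plus $\pi^+(Y)/4-\sigma(Y)$. If $\operatorname{res}(Y)\le\rho(Y)$, we may
\emph{remove} $Y$: we saturate these edges and sinks, update $\rho$ according
to~\eqref{eq:preflow}, and delete $Y$ from $X$. This preserves the invariants. The new value
of $\rho(X)$ is at most $\rho(X\setminus Y)+\operatorname{res}(Y)$.

We proceed in rounds. First, as long as some $S\in\cF$ has $\rho(S\cap X)>2\|\one_S\|_\pi$,
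we remove $S\cap X$. This is allowed, since
$\operatorname{res}(S\cap X)\le2a(\partial S)+\pi(S)$. Every vertex is removed only once, so
these steps take time $\Ot(m)$ if we keep a counter for each set. Next, we apply
Lemma~\ref{lem:flowcut} to the excesses in $X$, the remaining sinks in $X$, and the residual
capacities of $G'[X]$, with target $F=\rho(X)/2$. If it returns a flow, we add the flow to
$f$, add $\sigma'$ to $\sigma$, subtract $\rho'$ from $\rho$, and add the error to $d$. If it
returns a set, we intersect it with $X$ to get a set $Y$ with
$\rho(X\setminus Y)+\operatorname{res}(Y)<\rho(X)/2$, and we remove $Y$. In both cases
$\rho(X)$ drops by at least half.

After $O(\log n)$ rounds, $\rho(X)\le1/16$, and we move the remaining excess in $X$ into $d$.
Note that $\max_v|g(v)|\le\|g\|_\pi$ for every $g$, because $G$ is connected and all weights
are integers. We use accuracy $\Theta(1/(\Gamma\log n))$ in each round, with a small enough
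constant. By~\eqref{eq:dual}, we then have
\begin{equation}\label{eq:trimerror}
|\ip dg|\le\|g\|_\pi/8\qquad\text{for all }g.
\end{equation}
We let $\cC$ be the partition of $X$ by labels.

To prove (T1), let $Y=V\setminus X$, and let $c$ be the weight of the edges of $G'$ between
$Y$ and $X$. We have $\|\one_Y\|_\pi\le c+\rho_0(Y)+\pi^+(Y)$. Summing~\eqref{eq:preflow}
over $Y$ gives
\[
c+\pi^+(Y)/4\le\rho_0(Y)+\big(c+\rho_0(Y)+\pi^+(Y)\big)/8.
\]
So $7c+\pi^+(Y)\le9\rho_0(V)$, and $\pi'(V)\le\rho_0(V)+2c+\pi^+(Y)\le10\rho_0(V)\le P/2$.

Next, let $g\ge0$ vanish outside $X$, and let $\TV_\cC(g)$ be the contribution to $\TV(g)$ of
the edges inside the sets of $\cC$. Then $\TV(g)\le\TV_\cC(g)+\eta(g)$. We take the inner
product of~\eqref{eq:preflow} with $g$. All edges of $G'$ that enter $X$ are saturated, so
by~\eqref{eq:trimerror},
\[
\eta(g)+\pi^-(g)\le\TV_\cC(g)+\pi^+(g)/4+\big(\TV_\cC(g)+\eta(g)+\pi(g)\big)/8.
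\]
Rearranging, we obtain
\begin{equation}\label{eq:trace}
\eta(g)+\pi^-(g)\le2\TV_\cC(g)+\pi^+(g)/2.
\end{equation}
For (T2), take $\bar h$ from (L2). Then $\TV_\cC(g)\le\TV(h)$ and $\pi^+(g)\le\alpha\TV(h)$,
and~\eqref{eq:trace} bounds the remaining terms. For (T3), every edge counted by $\eta$ has
an end in $X$, so every $g\ge0$ satisfies $\eta(g)\le2\eta(g\one_X)+\TV(g)$.
By~\eqref{eq:trace}, this is at most $5\TV(g)+\pi(g\one_X)$.
\end{proof}

\subsection{Assembling the Basis}

Let $\cC_0$ consist of all singletons, let $X_0=V$, and let $\pi_0(v)$ be the weighted degree
of $v$. Given $\pi_{j-1}\ne0$ and a $\pi_{j-1}$-basis, we apply Lemma~\ref{lem:trim} to
obtain a collection $\cC_j$, its union $X_j$, and the next measure $\pi_j$. By (T1) and
integrality, $\pi_L=0$ for some $L=O(\log n)$. The following claim supplies the basis needed
for each step.

\begin{claim}
Fix $0\le j\le L$. For $0\le i\le j$, let $\mathcal R_i$ be the common refinement of the
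partitions $\cC_p\cup\{V\setminus X_p\}$ with $i\le p\le j$. Then
$\mathcal R_0\cup\dots\cup\mathcal R_j$ is a $\pi_j$-basis of quality $O(L^4\alpha)$.
\end{claim}
\begin{proof}
Every vertex lies in at most $j+1$ sets. Fix a function $h$. For $1\le p\le j$, let
$\bar h_p$ and $g_p$ be the functions given by (T2) for $\cC_p$. By (T2) and repeated use of
(T3),
\begin{equation}\label{eq:levels}
\pi_q(g_p)\le O(L\alpha)\|h\|_{\pi_j}\qquad\text{for }p-1\le q\le j.
\end{equation}
This also holds for $p=j+1$ if we put $X_{j+1}=V$, $\bar h_{j+1}=0$ and $g_{j+1}=|h|$.

Let $h_0=h$. For $1\le i\le j+1$, let $h_i(v)=\bar h_p(v)$, where $p\ge i$ is the least index
with $v\in X_p$. Consider any $q$ with $i-1\le q\le j$. If $q<p-1$, then $v$ lies in none of
$X_{q+1},\dots,X_{p-1}$, and so $\pi_q(v)\le\pi_{p-1}(v)$. Hence, by~\eqref{eq:levels},
\[
\pi_q(|h-h_i|)\le\sum_{p=i}^{j+1}\pi_{\max\{q,\,p-1\}}(g_p)\le O(L^2\alpha)\|h\|_{\pi_j}.
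\]
Now $h=\sum_{i=0}^j(h_i-h_{i+1})$, and $h_i-h_{i+1}$ is constant on every set
$S\in\mathcal R_i$. We let $\zeta_S$ be this constant. Each $\pi_q$ is at least the boundary
measure of $\cC_q$, so $\|\one_S\|_{\pi_j}\le2\sum_{q=i}^j\pi_q(S)$. Therefore
\[
\sum_S|\zeta_S|\cdot\|\one_S\|_{\pi_j}\le2\sum_{i=0}^j\sum_{q=i}^j\pi_q(|h_i-h_{i+1}|)
\le O(L^4\alpha)\|h\|_{\pi_j}.\qedhere
\]
\end{proof}

Thus every step can use $\Gamma=O(L^4\alpha)=\Ot(3^r\gamma)$, and for $j=L$ we obtain a cut
basis. This completes the proof of Theorem~\ref{thm:basis}.\qed

\paragraph{Remark.}
If we take $k\ge m/n$ in Lemma~\ref{lem:label}, then $\kappa=1$, and we can use $J'=J$
without bundling. The factor $3^r$ disappears, and with $k=\lceil m/n\rceil$ the instances of
\Dec have $\Ot(m)$ vertices. So a deterministic near-linear time algorithm for \Dec with
polylogarithmic quality would give deterministic time $\Ot(m)$ in Theorems~\ref{thm:main}
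and~\ref{thm:flow} for all graphs.

\section{An Algorithm for \Dec: Proof of Theorem~\ref{thm:decompose}}\label{sec:decompose}

This section uses the recursive cut-matching game of~\cite{CGL20}; see also~\cite{CS20}. We
claim no new idea here, and include a proof because we need explicit dependence on the depth
of the recursion. Let $N_0$ be the number of vertices of the input, let
$k=\max\{4,\lceil N_0^{1/j}\rceil\}$, and let $L=\log(2N_0)$.

\begin{lemma}\label{lem:cutorlink}
Let $H$ have $N\le\min\{k^i,N_0\}$ vertices and maximum degree at most $\Delta$, and let
$0<\varphi<1$. For some $\gamma_i=\poly(\Delta/\varphi)L^{O(i)}$, we can compute in time
$O(k^2N\gamma_i)$ one of the following:
\begin{itemize}
\item a cut with at most $\varphi N$ edges and at least $N/8$ vertices on each side; or
\item a set $Z$ with $|Z|\ge N/2$, such that $\dev_Z(h)\le\gamma_i\TV_H(h)$ for all $h$.
\end{itemize}
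\end{lemma}
\begin{proof}
We use induction on $i$; the case $N=1$ is trivial. Let $\lambda=\Theta(\Delta L/\varphi)$
and $\eta=\Theta(\lambda L/\varphi)$, with large enough constants. Initially all vertices are
\emph{alive}. We route weighted paths in $H$, and call an edge \emph{usable} while both of
its ends are alive and its load is less than $\eta$.

\paragraph{Connecting two sets.}
To \emph{connect} disjoint sets $A$ and $B$, we greedily match their alive vertices along
usable paths of length at most $\lambda$, using an Even--Shiloach tree. Suppose that both
sets still have unmatched alive vertices, forming sets $A'$ and $B'$. The balls of radius
$\lambda/2$ around $A'$ and $B'$ in the usable graph are disjoint, so one of them, say that
of $A'$, contains at most half of the alive vertices. A ball $U$ with more than
$\varphi|U|/2$ usable boundary edges grows by a factor $1+\varphi/(2\Delta)$ when its radius
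increases by one. Hence some ball $U$ around $A'$, of radius at most $\lambda/2$, has at most
$\varphi|U|/2$ such edges. We kill its vertices. In all cases, at the end of the procedure
one of $A,B$ has no unmatched alive vertex. The running time is $O(\Delta N\lambda)$.

The paths routed below have total weight $O(NL)$. So at most $\varphi N/2$ edges reach load
$\eta$, and no load exceeds $\eta+1$. As soon as $N/8$ vertices are dead, the cut between the
dead and the alive vertices is a valid output, and we stop. We assume that this never
happens.

\paragraph{Small sets.}
Let $g=\lceil N/k\rceil$ and $z=\lceil g/2\rceil$. While at least $g$ alive vertices are
unused, we take $g$ of them and build a multigraph $W$ on them, initially empty. In each
round we apply the lemma recursively to $W$, with parameter $1/128$ in place of $\varphi$. If
it returns a set, we record $z$ vertices of the set and mark them as used; this ends the
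attempt. If it returns a cut, we connect its two sides by paths of weight $1$. If the
matching has at least $g/16$ edges, we add it to $W$ and continue. Otherwise at least $g/16$
of the $g$ vertices have died, and we abandon the attempt.

By Lemma~\ref{lem:entropy}, an attempt has $O(L)$ rounds, and so $W$ has maximum degree
$O(L)$. At most $2k$ attempts are abandoned. The others record disjoint sets $Z_1,\dots,Z_p$,
with $p\le2k$. Every edge of every graph $W$ comes from a routed path, so
\[
\sum_{s=1}^p\dev_{Z_s}(h)\le\gamma'(\eta+1)\TV_H(h),
\]
where $\gamma'$ is the quality of the recursive calls.

\paragraph{Merging.}
We connect every two of the sets $Z_s$ by paths of weight $1/p$. We then call $Z_s$
\emph{good} if at least half of its vertices are alive, and we output the union $Z$ of the
good sets. The number of vertices outside $Z$ is at most $g-1$ plus twice the number of dead
vertices. So $|Z|\ge N/2$, and there are at least $p/2$ good sets.

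Let $c_s$ be a median of $h$ on $Z_s$. The matching $M_{st}$ between two good sets has at
least $z/2$ edges. Therefore
\[
z|c_s-c_t|\le2\big(\dev_{Z_s}(h)+\dev_{Z_t}(h)+\TV_{M_{st}}(h)\big).
\]
Also, $\sum_{s<t}\TV_{M_{st}}(h)\le p(\eta+1)\TV_H(h)$. We bound $\dev_Z(h)$ using the
constant $c_s$, and average over the good sets $Z_s$. This gives
$\dev_Z(h)\le(5\gamma'+8)(\eta+1)\TV_H(h)$.

We connect sets $O(kL+k^2)$ times, and the recursive calls have $O(NL)$ vertices in total.
Below the top level, $\Delta/\varphi=O(L)$. So each further level multiplies both the quality
and the running time by $L^{O(1)}$.
\end{proof}

We now prove Theorem~\ref{thm:decompose}. We process sets $U$ recursively, starting with
$V(H)$, and apply Lemma~\ref{lem:cutorlink} to $H[U]$. If it returns a cut, we recurse on
both sides.

Suppose that it returns a set $Z$. Let $\lambda=\lceil\Delta/\varphi\rceil$. We greedily
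route the vertices of $U\setminus Z$ to $Z$ along paths in $H[U]$ of length at most
$\lambda$. A vertex of $Z$ accepts at most two paths, and an edge carries at most
$\lceil\lambda/\varphi\rceil$ paths. There are at most $|U|/2$ paths. So at most
$\varphi|U|/2$ edges become full, and at least $|U|/4$ vertices of $Z$ can still accept a
path. Consider the balls of radii $0,\dots,\lambda-1$ around the set of unrouted vertices, in
the graph of edges that are not full. They have at most $3|U|/4$ vertices each, and their
boundaries are disjoint. Hence one of them, $U'$, has at most $\varphi|U|$ boundary edges in
$H[U]$, including the full ones. We output the cluster $C=U\setminus U'$ and recurse on $U'$.
Every vertex of $C$ lies in $Z$ or is routed to it, so
\[
\dev_C(h)\le3\dev_Z(h)+\lceil\lambda/\varphi\rceil\TV_{H[U]}(h)
\le\big(3\gamma_j+\lceil\lambda/\varphi\rceil\big)\TV_{H[U]}(h).
\]
The recursion has depth $O(L)$, and the sets at each depth are disjoint. So $O(\varphi N_0L)$
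edges join different clusters, and the quality is $O(L(\gamma_j+\lambda/\varphi))$. Choosing
$\varphi=\Theta(\delta/L)$ with a small enough constant completes the proof.\qed

\end{document}
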